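\documentclass[11pt]{article}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,hyperref}

\newtheorem{theorem}{Theorem}
\renewcommand{\thetheorem}{\Alph{theorem}}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{conj}[thm]{Conjecture}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}

\newcommand{\cA}{\mathcal A}\newcommand{\cC}{\mathcal C}\newcommand{\cD}{\mathcal D}
\newcommand{\cM}{\mathcal M}\newcommand{\cR}{\mathcal R}\newcommand{\cY}{\mathcal Y}
\newcommand{\cZ}{\mathcal Z}\newcommand{\KK}{\mathbb K}\newcommand{\BB}{\mathbb B}
\newcommand{\TT}{\mathbb T}\newcommand{\Fp}{\mathbb F_p}\newcommand{\one}{\mathbf 1}
\newcommand{\mm}{\mathfrak m}\newcommand{\Sp}{\mathrm{Sp}}\newcommand{\Cat}{\mathrm{Cat}}
\newcommand{\perf}{\mathrm{perf}}\newcommand{\Perf}{\mathrm{Perf}}
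\newcommand{\Mod}{\mathrm{Mod}}\newcommand{\Mot}{\mathrm{Mot}}
\newcommand{\CAlg}{\mathrm{CAlg}}\newcommand{\Ind}{\mathrm{Ind}}
\newcommand{\THH}{\mathrm{THH}}\newcommand{\HH}{\mathrm{HH}}\newcommand{\TC}{\mathrm{TC}}
\newcommand{\Ktop}{K^{\mathrm{top}}}\newcommand{\at}{\mathrm{at}}
\newcommand{\cn}{\mathrm{cn}}\newcommand{\dbl}{\mathrm{dbl}}
\newcommand{\iso}{\xrightarrow{\ \sim\ }}
\DeclareMathOperator*{\colim}{colim}

\title{Periods and the lattice conjecture\\ for chromatically localized algebraic $K$-theory}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove an analogue of the lattice conjecture of Katzarkov--Kontsevich--Pantev and Blanc at every prime and every height $n\ge1$. After a faithfully flat extension of scalars, the Hochschild homology of any smooth and proper $K(n)$-local category over a Lubin--Tate spectrum $E_n$ is the base change of a perfect $E_{n+1}$-module obtained from $T(n+1)$-localized $K$-theory. The proof attaches a non-zero period ring of height $n$ to every non-zero commutative algebra in $T(n+1)$-local motives. Using the cyclotomic Frobenius, we deduce that, modulo the maximal ideal, Chern characters span a finite $\Fp$-lattice in Hochschild homology and endofunctors act through a finite monoid. For local systems on $\pi$-finite $p$-spaces, the comparison is a transchromatic character isomorphism.
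\end{abstract}

\tableofcontents

\section{Introduction}

\subsection{Background}

Fix a prime $p$ and a height $n\ge1$, and write $\KK:=L_{T(n+1)}K$. The redshift philosophy of Ausoni and Rognes \cite{AR} suggests that $\KK$ should do for ring spectra of height $n$ what \'etale and topological $K$-theory do for algebraic varieties. It is now known that $K$-theory raises the height of a commutative ring spectrum by exactly one \cite{LMMT,CMNN,Yuan,BSY}. Ben-Moshe, Carmeli, Schlank and Yanovski showed further that $\KK$ respects higher semiadditive structure, and hence cyclotomic extensions and the Fourier transform. Their basic result extends a theorem of \cite{CMNN}.

\begin{thm}[{\cite[Theorem A]{BCSY}}]\label{descent}
The functor $\KK$ preserves limits and colimits of $L_n^f$-local stable $\infty$-categories indexed by $\pi$-finite $p$-spaces.
\end{thm}

Let $E=E_n(L)$ be the Lubin--Tate spectrum of an algebraically closed field $L$ of characteristic $p$. An $E$-linear category has two decategorifications: $\KK$, of height $n+1$, and Hochschild homology, of height $n$. For the category of local systems on a $\pi$-finite $p$-space $A$, the first is the $\KK(E)$-homology of $A$, by Theorem~\ref{descent}. The second is the $E$-homology of the free loop space $\mathcal LA$. Character theory \cite{HKR,Stapleton,Ell3} says that $E_{n+1}[A]$ and $E_n[\mathcal LA]$ become isomorphic over a common extension of scalars. One may ask whether this reflects a relation between the two decategorifications that holds for all sufficiently finite categories.

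At height zero, this question is a central problem of noncommutative Hodge theory. Blanc \cite{Blanc} defined the topological $K$-theory of a complex dg category. Its $p$-completion is $K(1)$-localized algebraic $K$-theory \cite{AH}.

\begin{conj}[Lattice conjecture, \cite{KKP,Blanc}]\label{lattice-conj}
For a smooth and proper dg category $\cC$ over $\mathbb C$, the Chern character $\Ktop(\cC)\otimes\mathbb C\to\mathrm{HP}(\cC)$ is an isomorphism.
\end{conj}

The conjecture is known for schemes \cite{Blanc} and for various other families, see for instance \cite{Konovalov}. The closest work to ours is the recent preprint \cite{Periods} on its $p$-adic counterpart, again at height zero. We do not use its results. To our knowledge, at positive height no comparison was available for general smooth and proper categories.

\subsection{The Lattice Theorem}

For a $T(n)$-local commutative ring spectrum $R$, let $\Cat_R$ be the symmetric monoidal $\infty$-category of compactly generated $T(n)$-local $R$-linear categories. Morphisms are required to preserve colimits and compact objects. We call its dualizable objects \emph{smooth and proper}, and we write $\HH(\cC)$ for the $T(n)$-localized topological Hochschild homology of $\cC$. Let $\cM_R$ be the category of $T(n+1)$-local localizing motives over $R$, and let $M(\cC)\in\cM_R$ be the motive of $\cC$. These notions are set up in Section~\ref{sec-motives}.

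\begin{theorem}[Lattice Theorem, Theorem~\ref{lattice}]\label{thmA}
There are an algebraically closed field $L'$ and a commutative algebra $\Omega\in\cM_E$ with $\KK(\Omega)\simeq E':=E_{n+1}(L')$, such that
\[
\Ktop(\cC):=\KK(M(\cC)\otimes\Omega)
\]
has the following properties for smooth and proper $\cC\in\Cat_E$.
\begin{enumerate}
\item It is a perfect $E'$-module, and it is symmetric monoidal in $\cC$.
\item There are a Lubin--Tate spectrum $B$ of height $n$, flat maps of commutative ring spectra $E\to B\leftarrow E'$ with the first faithfully flat, and a symmetric monoidal natural isomorphism
\[
\HH(\cC)\otimes_EB\iso\Ktop(\cC)\otimes_{E'}B.
\]
\end{enumerate}
\end{theorem}

The main assertion is (2), and it does not depend on our construction of $\Ktop$. We prove it for \emph{every} exact symmetric monoidal functor from dualizable objects of $\cM_E$ to perfect $E'$-modules.

\subsection{Finiteness of Chern Characters}

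Over $\mathbb C$, a lattice forces algebraic classes to be rigid, as in the finite generation of the N\'eron--Severi group. The chromatic lattice has a similar consequence, whose statement involves neither $K$-theory nor height $n+1$. Let $\mm\subset\pi_0E$ be the maximal ideal. For smooth and proper $\cC$ put
\[
V_i(\cC):=\pi_i\big(\HH(\cC)\otimes_EE/\mm\big),
\]
a finite dimensional $L$-vector space. A morphism $x\colon\one\to\cC$ in $\Cat_E$, that is, an object of $\cC$ which is compact modulo $\mm$, has a Chern character $\mathrm{ch}(x)\in V_0(\cC)$.

\begin{theorem}[Finiteness, Theorem~\ref{finiteness}]\label{thmB}
Let $\cC\in\Cat_E$ be smooth and proper.
\begin{enumerate}
\item The subgroup $N\subset V_0(\cC)$ generated by Chern characters is finite, and $N\otimes_{\Fp}L\to V_0(\cC)$ is injective.
\item The endomorphisms of $\cC$ in $\Cat_E$ act on $V_i(\cC)$ through a monoid with at most $p^{d^2}$ elements, where $d=\dim V_i(\cC)$. Their characteristic polynomials have coefficients in $\Fp$.
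\end{enumerate}
\end{theorem}

Here $L$ is arbitrarily large, and objects and functors may vary in families. The Lefschetz formula alone does not give this, since supertraces miss nilpotent operators, multiplicities divisible by $p$, and cancellation between $V_0$ and $V_1$.

\subsection{Periods}

Both results come from a comparison theorem that holds telescopically, over any base and with any motivic coefficients. We say that $\Omega\in\CAlg(\cM_R)$ \emph{splits} $\cC$ if the $\Omega$-module $M(\cC)\otimes\Omega$ lies in the thick subcategory generated by $\Omega$.

\begin{theorem}[Period Isomorphism, Theorems~\ref{nonzero} and~\ref{comparison}]\label{thmC}
Let $R\in\CAlg(\Sp_{T(n)})$. To each $\Omega\in\CAlg(\cM_R)$ is attached a $T(n)$-local commutative ring spectrum $\BB_\Omega$, with maps $\HH(R)\to\BB_\Omega\leftarrow\KK(\Omega)$, such that:
\begin{enumerate}
\item If $\Omega\ne0$, then $\BB_\Omega\neq0$.
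\item For smooth and proper $\cC$ split by $\Omega$, there is a symmetric monoidal natural isomorphism of $T(n)$-local modules
\[
\HH(\cC)\otimes_{\HH(R)}\BB_\Omega\iso\KK(M(\cC)\otimes\Omega)\otimes_{\KK(\Omega)}\BB_\Omega.
\]
\end{enumerate}
\end{theorem}

Together with Theorem~\ref{descent}, these results give a character isomorphism for any action of a $\pi$-finite $p$-group on a smooth and proper $E$-linear category (Corollary~\ref{characters}).

\begin{rem}
The hypothesis $n\ge1$ is essential to the proof, which says nothing about Conjecture~\ref{lattice-conj} itself. The functor $\Ktop$ depends on choices. We do not prove that it is unique, or that it determines $\KK(\cC)$.
\end{rem}

\subsection{Outline of the Proof}

\subsubsection{The Period Ring}

The Dennis trace into $\HH$ is destroyed by $T(n+1)$-localization, so it cannot be used directly. Instead, we regard $\Omega$ as an unlocalized motive and take its connective cover, in the $t$-structure generated by connective ring spectra. Applying $\THH$ gives a connective cyclotomic ring $X_\Omega$, and we set $\BB_\Omega:=L_{T(n)}X_\Omega$. Trace methods recover $\KK(\Omega)$ from $\TC(X_\Omega)$. If $\BB_\Omega$ were zero, the upper bound for redshift, applied to the ring $X_\Omega$ itself, would force $\KK(\Omega)=0$. This use of the equivariant trace follows Yuan \cite{Yuan}.

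\subsubsection{Comparison and Frobenius}

Every stable category has a functorial connective model with the same $T(n)$-local $\THH$. This produces the period map. It is a monoidal transformation, so it is invertible on dualizable objects. The Frobenius of $X_\Omega$ fixes the scalars coming from $\KK(\Omega)$ and raises those coming from $R$ to the $p$-th power. We show that scalars common to both sides therefore reduce into $\Fp$, which gives Theorem~\ref{thmB}.

\subsubsection{The Splitting Algebra}

It remains to find one $\Omega$ that splits all smooth and proper categories. We apply the refinement construction of Efimov and Scholze \cite{Efimov,MW} to Hochschild homology over the ring $(\tau_{\ge0}E_{n+1})^{tC_p}$, which also appears in \cite{Yuan}. A compact operator argument in the style of Cartan--Serre and Kiehl shows that the resulting realization of a dualizable motive is finite. It is a variant of the Fredholm property of \cite{Andreychev}.

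\section{Chromatic Motives}\label{sec-motives}

In this section we transfer the known properties of $\KK$ to motives, and construct the functor $M$. From now on `category' means `$\infty$-category', $\hom$ denotes mapping spectra, and $\TT$ is the circle group.

\subsection{Recollections}

\begin{thm}[{\cite[Purity Theorem and \S4]{LMMT}, \cite{CMNN}}]\label{purity}
On associative ring spectra, the functor $\KK\colon\mathrm{Alg}(\Sp)\to\Sp_{T(n+1)}$
\begin{enumerate}
\item inverts $T(n)\oplus T(n+1)$-equivalences,
\item preserves sifted colimits, and
\item agrees with $L_{T(n+1)}\TC$ on connective rings, via the cyclotomic trace.
\end{enumerate}
\end{thm}

\begin{thm}[{\cite{Hahn}, \cite[Theorem D]{BSY}}]\label{null}
Let $S$ be a commutative ring spectrum and $h\ge1$. If $L_{T(h)}S=0$, then $L_{T(h+1)}S=0$. If $L_{T(h)}S\ne0$, then $S$ admits a commutative ring map to a height $h$ Lubin--Tate spectrum of an algebraically closed field.
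\end{thm}

For a commutative ring spectrum $k$, let $\Cat_k^\perf$ be the category of small idempotent complete stable $k$-linear categories. Each of its objects is a filtered colimit of categories $\Perf(A)$ with $A$ a $k$-algebra. Let $\Mot_k$ be the target of the universal finitary localizing invariant of $\Cat_k^\perf$ \cite{BGT,BGT2}. It is presentably symmetric monoidal, and its unit is compact and corepresents $K$.

\begin{thm}[{\cite{Efimov}, see also \cite[\S1.1]{MW}}]\label{rigid}
The category $\Mot_k$ is rigid. In particular:
\begin{enumerate}
\item If $K(N\otimes Z)=0$ for all $Z\in\Mot_k$, then $N=0$.
\item Every colimit preserving symmetric monoidal functor from $\Mot_k$ to a presentably symmetric monoidal stable category $\cD$ lifts to such a functor $\Mot_k\to\Ind(\cD^\kappa)$, for a sufficiently large regular cardinal $\kappa$.
\end{enumerate}
\end{thm}

\subsection{Purity for Motives}

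\begin{defn}
Put $\cM_k:=\Mot_k\otimes\Sp_{T(n+1)}$, and let $U_k\colon\Cat_k^\perf\to\cM_k$ be the resulting invariant. We write $U_k(A):=U_k(\Perf(A))$, and $\KK(N):=\hom(\one,N)$ for $N\in\cM_k$.
\end{defn}

As the unit of $\Mot_k$ is compact, the functor $\KK\colon\cM_k\to\Sp_{T(n+1)}$ preserves colimits and satisfies $\KK(U_k(\cA))\simeq\KK(\cA)$.

\begin{prop}\label{mot-purity}
The functors $\KK(-\otimes U_k(A'))$, for $A'$ a $k$-algebra, are jointly conservative on $\cM_k$. The functor $A\mapsto U_k(A)$ on $k$-algebras inverts $T(n)\oplus T(n+1)$-equivalences and preserves sifted colimits.
\end{prop}

\begin{proof}
Suppose all these functors kill the localization of $N\in\Mot_k$. The motives of algebras generate $\Mot_k$, so $K(T(n+1)\otimes N\otimes Z)=0$ for all $Z$. By Theorem~\ref{rigid}(1) we have $T(n+1)\otimes N=0$, so the localization of $N$ vanishes. The second claim now follows from Theorem~\ref{purity}, because $-\otimes_kA'$ preserves both the equivalences and the colimits in question.
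\end{proof}

\begin{cor}\label{relative}
For a commutative $k$-algebra $S$, the assignment $U_S(\cA)\mapsto U_k(\cA)$ extends to a colimit preserving symmetric monoidal functor
$\cM_S\to\Mod_{U_k(S)}(\cM_k)$.
\end{cor}

\begin{proof}
The functor $U_k\colon\Cat_S^\perf\to\Mod_{U_k(S)}(\cM_k)$ is a unital lax symmetric monoidal finitary localizing invariant. It suffices to see that it is strong monoidal on $S$-algebras. We have $A\otimes_SA'\simeq|A\otimes_kS^{\otimes_k\bullet}\otimes_kA'|$ as $k$-algebras, and $U_k$ preserves this realization by Proposition~\ref{mot-purity}.
\end{proof}

\subsection{Smooth and Proper Categories}

Let $R\in\CAlg(\Sp_{T(n)})$. By \cite[\S2]{BCSY}, compactly generated $T(n)$-local categories form a symmetric monoidal category, whose tensor product preserves colimits and which is $\infty$-semiadditive. The category of $T(n)$-local $R$-modules is a commutative algebra in it, and $\Cat_R$ denotes the category of modules over this algebra.

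The symmetric monoidal functor
\[
\ell\colon\Cat_R^\perf\longrightarrow\Cat_R,\qquad\cA\longmapsto\Ind(\cA)\otimes\Sp_{T(n)},
\]
has a fully faithful, lax symmetric monoidal right adjoint $\cC\mapsto\cC^\at$. Here $\cC^\at$ consists of the objects $x$ such that $F\otimes x$ is compact, for $F$ a finite spectrum of type $n$.

\begin{defn}
For $\cC\in\Cat_R$, put $M(\cC):=U_R(\cC^\at)$ and $\HH(\cC):=L_{T(n)}\THH(\cC^\at)$. We also write $\HH(R):=L_{T(n)}\THH(R)$.
\end{defn}

\begin{lem}\label{monoidal}
The functors $M\colon\Cat_R\to\cM_R$ and $\HH\colon\Cat_R\to\Mod_{\HH(R)}(\Sp_{T(n)})$ are symmetric monoidal. Moreover, $M(\cC)\simeq U_R(\cC^\omega)$.
\end{lem}

\begin{proof}
Every $\cA\in\Cat_R^\perf$ is $L_n^f$-local, so by \cite[\S2]{BCSY} there is a natural exact sequence
\[
(\ell\cA)^\omega\longrightarrow\cA\longrightarrow L_{n-1}^f\cA.
\]
The mapping spectra of the last term are $T(n)\oplus T(n+1)$-acyclic. It is therefore killed by $L_{T(n)}\THH$, and also by $U_R$ in view of Proposition~\ref{mot-purity}. This gives the last claim, and shows that these two symmetric monoidal invariants invert every functor inverted by $\ell$. Such functors include the lax monoidal structure maps of $(-)^\at$.
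\end{proof}

\begin{rem}\label{HHE}
We have $\HH(E)\simeq E$. Indeed, $T(n)$- and $K(n)$-localization agree on $E$-modules. By \cite[Theorem 5.0.2]{Ell2}, the space of maps from $E$ to a complex periodic $K(n)$-local commutative ring is discrete, so it agrees with its free loop space.
\end{rem}

\section{Periods}

In this section we prove Theorem~\ref{thmC} and study the Frobenius of the period ring. Throughout, $R$ is a $T(n)$-local commutative ring spectrum.

\subsection{Connective Motives}

Let $U\colon\Cat^\perf\to\Mot$ be the unlocalized universal invariant over the sphere. Let $\Mot_{\ge0}\subset\Mot$ be generated under colimits and extensions by the $U(A)$ with $A$ a connective ring spectrum. Compact $A$ suffice, so this is the connective part of a $t$-structure \cite[Proposition 1.4.4.11]{HA}. It contains the unit and is closed under tensor products. The colimit preserving symmetric monoidal functor $\THH$ carries it to connective cyclotomic spectra.

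\begin{lem}\label{KTC}
For $N\in\Mot_{\ge0}$, the trace $K(N)\to\TC(\THH(N))$ is a $T(n+1)$-equivalence.
\end{lem}

\begin{proof}
For generators this is Theorem~\ref{purity}(3). Both sides are exact, and both preserve colimits modulo $p$. For the target, this holds because $\TC/p$ preserves colimits of connective cyclotomic spectra \cite[Corollary 2.15]{CMM}.
\end{proof}

Base change and localization give a colimit preserving symmetric monoidal functor $\Mot_{\ge0}\to\cM_R$. Let $\rho$ be its lax symmetric monoidal right adjoint.

\begin{defn}
The \emph{period functor} is the lax symmetric monoidal functor
\[
\Pi\colon\cM_R\longrightarrow\Sp_{T(n)},\qquad\Pi(N):=L_{T(n)}\THH(\rho N).
\]
\end{defn}

\begin{lem}\label{exact}
The functor $\Pi$ is exact.
\end{lem}

\begin{proof}
The functor $\rho$ is an exact functor $\cM_R\to\Mot$ followed by $\tau_{\ge0}$. For a fiber sequence $N'\to N\to N''$ in $\Mot$, the cofiber $H$ of
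\[
\tau_{\ge0}N'\longrightarrow\mathrm{fib}(\tau_{\ge0}N\to\tau_{\ge0}N'')
\]
is concentrated in degree $-1$. So the ring spectrum $\hom(H,H)$ is bounded above, and it is $T(n)$-acyclic since $n\ge1$. The same then holds for its module $\THH(H)$.
\end{proof}

\begin{prop}\label{period-map}
There is a map $\HH(\cC)\to\Pi(M(\cC))$ of lax symmetric monoidal functors of $\cC\in\Cat_R$.
\end{prop}

\begin{proof}
The forgetful functor from $\Cat^\perf$ to small additive categories has a symmetric monoidal left adjoint, the stable envelope. For $\cA\in\Cat_R^\perf$, let $\cA^\cn$ be the stable envelope of its underlying additive category. This construction is lax symmetric monoidal, and so is the counit $\cA^\cn\to\cA$.

The counit is the filtered colimit of the functors
\[
\Perf(\tau_{\ge0}\hom(x,x))\longrightarrow\Perf(\hom(x,x)),
\]
where $x$ runs over the sums of finite sets of objects of $\cA$. Hence $U(\cA^\cn)\in\Mot_{\ge0}$, and the counit induces an isomorphism on $L_{T(n)}\THH$.

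The $R$-linear extension of the counit gives a map $U_R(R\otimes\cA^\cn)\to U_R(\cA)$, with adjoint $U(\cA^\cn)\to\rho\,U_R(\cA)$. Apply $L_{T(n)}\THH$ and take $\cA=\cC^\at$.
\end{proof}

\subsection{The Period Ring}

\begin{defn}
For $\Omega\in\CAlg(\cM_R)$, put $X_\Omega:=\THH(\rho\Omega)$, a connective commutative algebra in cyclotomic spectra. The \emph{period ring} of $\Omega$ is $\BB_\Omega:=\Pi(\Omega)=L_{T(n)}X_\Omega$.
\end{defn}

The ring $X_\Omega$ has two kinds of scalars. The maps $U(\tau_{\ge0}R)\to U(\Perf(R)^\cn)\to\rho\one\to\rho\Omega$ make it a cyclotomic $\THH(\tau_{\ge0}R)$-algebra. By adjunction we also have
\begin{equation}\label{K-rho}
\tau_{\ge0}\KK(\Omega)\simeq\tau_{\ge0}K(\rho\Omega),
\end{equation}
which maps to $\TC(X_\Omega)$ by the trace.

\begin{lem}\label{blueshift}
Let $Y$ be a commutative ring spectrum with a $\TT$-action. If $Y$ is $T(n)$-acyclic, then $Y^{h\TT}$ and $Y^{t\TT}$ are $T(n+1)$-acyclic.
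\end{lem}

\begin{proof}
By Theorem~\ref{null}, $Y$ is also $T(n+1)$-acyclic, so $\KK(Y)=0$ by Theorem~\ref{purity}(1). Since $\THH(Y)$ is the free commutative ring with $\TT$-action on $Y$, the identity extends to an equivariant ring map $\THH(Y)\to Y$. We obtain ring maps
\[
K(Y)\longrightarrow\THH(Y)^{h\TT}\longrightarrow Y^{h\TT}\longrightarrow Y^{t\TT},
\]
and the claim follows.
\end{proof}

\begin{thm}\label{nonzero}
If $\Omega\ne0$, then $L_{T(n+1)}X_\Omega^{t\TT}\ne0$ and $\BB_\Omega\ne0$.
\end{thm}

\begin{proof}
The unit of $\Omega$ is not null, so $\KK(\Omega)\ne0$. By \eqref{K-rho} and Lemma~\ref{KTC},
\[
L_{T(n+1)}\TC(X_\Omega)\simeq\KK(\Omega)\neq0.
\]
As a $\tau_{\ge0}R$-module, $X_\Omega$ is $T(n+1)$-acyclic. So are its homotopy orbits, and therefore $X_\Omega^{h\TT}\to X_\Omega^{t\TT}$ is a $T(n+1)$-equivalence. After $p$-completion, $\TC(X_\Omega)$ is the fiber of a map between these two spectra \cite{NS}, so they cannot both be acyclic. This proves the first claim, and Lemma~\ref{blueshift} gives the second.
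\end{proof}

\subsection{The Period Isomorphism}

Let $\langle\Omega\rangle\subset\Mod_\Omega(\cM_R)$ be the thick subcategory generated by $\Omega$. The functor $\KK$ identifies it with $\Perf(\KK(\Omega))$. By Lemma~\ref{exact}, the lax symmetric monoidal functor
\[
\Pi\colon\langle\Omega\rangle\longrightarrow\Mod_{\BB_\Omega}(\Sp_{T(n)})
\]
is exact. It preserves the unit, which generates the source, so it is symmetric monoidal. It is thus base change along a commutative ring map $\KK(\Omega)\to\BB_\Omega$:
\begin{equation}\label{Pi-formula}
\Pi(N)\simeq\KK(N)\otimes_{\KK(\Omega)}\BB_\Omega\qquad\text{for }N\in\langle\Omega\rangle.
\end{equation}
On $\pi_0$, this ring map is given by \eqref{K-rho} followed by the trace.

\begin{thm}\label{comparison}
For smooth and proper $\cC\in\Cat_R$ split by $\Omega$, the map of Proposition~\ref{period-map} induces a symmetric monoidal natural isomorphism of $T(n)$-local $\BB_\Omega$-modules
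\[
\HH(\cC)\otimes_{\HH(R)}\BB_\Omega\iso\KK(M(\cC)\otimes\Omega)\otimes_{\KK(\Omega)}\BB_\Omega.
\]
\end{thm}

\begin{proof}
The composite $\HH(\cC)\to\Pi(M(\cC))\to\Pi(M(\cC)\otimes\Omega)$ is a map of lax symmetric monoidal functors. Extending scalars and using \eqref{Pi-formula}, we obtain the displayed map as a monoidal transformation.

By Lemma~\ref{monoidal}, the smooth and proper categories split by $\Omega$ form a full symmetric monoidal subcategory of $\Cat_R$ closed under duals. On this subcategory, both sides are symmetric monoidal functors. A monoidal transformation between symmetric monoidal functors is invertible at every dualizable object, the inverse being the transpose of its value at the dual.
\end{proof}

\subsection{The Frobenius}

The next result limits the scalars that the two sides of the period isomorphism can share.

\begin{prop}\label{frobenius}
Let $\Omega\ne0$, let $c\in\pi_0R$ and let $c'\in\pi_0\KK(\Omega)$. If $\BB_\Omega[(c'-c)^{-1}]$ is $T(n)$-acyclic, then $c^p-c$ is not a unit of $\pi_0R$.
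\end{prop}

\begin{proof}
Write $X:=X_\Omega$, and consider the elements $z:=c'-c$ and $w:=c'-c^p$ of $\pi_0X$. As $\TT$ acts trivially on $\pi_0X$, the localizations of $X$ at its elements inherit $\TT$-actions. By hypothesis $X[z^{-1}]$ is $T(n)$-acyclic, so $X[z^{-1}]^{t\TT}$ is $T(n+1)$-acyclic by Lemma~\ref{blueshift}.

We claim that the same holds for $Y:=X[w^{-1}]$. Consider the ring maps
\[
X\xrightarrow{\ \varphi\ }X^{tC_p}\longrightarrow Y^{tC_p}\longrightarrow(\pi_0Y)^{tC_p}.
\]
On $\pi_0$, the composite lands in $(\pi_0Y)/p$. It sends $c$ to $c^p$, because $c$ comes from $\THH(\tau_{\ge0}R)$ \cite[\S\S IV.1--IV.2]{NS}. It sends $c'$ to $c'$, because $c'$ comes from $\TC(X)$. Hence it sends $z$ to the unit $w$.

By \cite[Lemma I.2.6]{NS}, $Y^{tC_p}$ is the limit of the tower $(\tau_{\le j}Y)^{tC_p}$, whose layers are $(\pi_0Y)^{tC_p}$-modules. So $\varphi(z)$ is already a unit in $Y^{tC_p}$. Thus $Y^{tC_p}$ is an $X[z^{-1}]$-algebra, and is $T(n)$-acyclic. Apply Lemma~\ref{blueshift} to its residual circle action. The fixed points of this action are the $p$-completion of $Y^{t\TT}$ \cite[Lemma II.4.2]{NS}, which proves the claim.

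If $z-w=c^p-c$ were a unit, we would have an equivariant pullback
\[
X\simeq X[z^{-1}]\times_{X[(zw)^{-1}]}X[w^{-1}].
\]
The Tate constructions of the outer terms are $T(n+1)$-acyclic, and that of the middle term is an algebra over them. Hence $X^{t\TT}$ would be $T(n+1)$-acyclic, contradicting Theorem~\ref{nonzero}.
\end{proof}

\section{Topological $K$-Theory}

In this section we construct an algebra that splits every smooth and proper $E$-linear category, and deduce Theorem~\ref{thmA}.

\subsection{A Tate Construction}

Let $e:=\tau_{\ge0}E_{n+1}(L)$, so that $\pi_*e=W(L)[[u_1,\dots,u_n]][u]$ with $|u|=2$. Give $e$ the trivial $\TT$-action and put
\[
D:=e^{tC_p},\qquad Q:=e^{t\TT}.
\]
The ring $D$ has a residual circle action with fixed points $Q$ \cite[Lemma II.4.2]{NS}. Let $t$ be a complex orientation and set $x:=ut$. We choose the parameters so that the $p$-series $[p](x)$ has leading term $u_ix^{p^i}$ modulo $(p,u_1,\dots,u_{i-1})$, where $u_{n+1}$ is a unit. With $\xi:=[p](x)/x$, the rings $Q$ and $D$ are even periodic and
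\[
\pi_0Q=W(L)[[u_1,\dots,u_n,x]],\qquad\pi_0D=\pi_0Q/\xi,
\]
see \cite[\S I.4]{NS}. Modulo $I:=(p,u_1,\dots,u_n)$, the element $\xi$ is a unit multiple of a power of $x$. Hence $D$ is $T(n+1)$-acyclic. For the same reason, $T(n+1)$-localization of $Q[\xi^{-1}]$-modules is completion at $I$.

\begin{lem}\label{igusa}
Let $R_0:=L_{T(n)}D$. There is a filtered diagram of separable commutative $R_0$-algebras $R_\alpha$, finite free of positive rank, and a commutative ring map
\[
E\longrightarrow R_\infty:=L_{T(n)}\colim_\alpha R_\alpha.
\]
\end{lem}

\begin{proof}
All rings over $D$ are complex orientable, so their $T(n)$- and $K(n)$-localizations agree. Put $I_n:=(p,u_1,\dots,u_{n-1})$. Modulo $I_n$ we have $[p](x)=x^{p^n}g$, where $g\equiv u_n$ modulo $x$ and $g\not\equiv0$ modulo $u_n$. Thus $L[[u_n,x]]/g\cong L[[x]]$, and $u_n$ is non-zero in this quotient. It follows that $R_0=D[(u_nx)^{-1}]^\wedge_{I_n}$ is even periodic, and that $F:=R_0/I_n$ is a field spectrum of height $n$ with $\pi_0F=L((x))$.

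Let $E_n$ be the Lubin--Tate spectrum of the Honda formal group over $\mathbb F_{p^n}$, with Morava stabilizer group $\mathbb G$. It is the $K(n)$-local filtered colimit of the rings $E_n^{hG_\alpha}$, for $G_\alpha\subset\mathbb G$ open and normal. These are finite Galois extensions of the $K(n)$-local sphere, and in particular are dualizable \cite{DH,Rognes}. Put $R_\alpha:=L_{K(n)}(R_0\otimes E_n^{hG_\alpha})$.

By Landweber exactness, $F_*E_n$ is even and non-zero. The Galois condition gives
\[
F_*E_n^{hG_\alpha}\otimes_{F_*}F_*E_n\cong\prod_{\mathbb G/G_\alpha}F_*E_n.
\]
So the finite dimensional module $F_*E_n^{hG_\alpha}$ is even and non-zero. Lifting a basis shows that $R_\alpha$ is finite free of positive rank, and it is separable by the Galois condition.

Finally, $\pi_0R_\infty/I_n$ is an $L$-algebra over which the formal group is the Honda formal group. The universal property of $E$ \cite[Theorem 5.0.2]{Ell2} provides the map.
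\end{proof}

Let $\cD:=\Mod_D(\Sp^{B\TT})$, formed with the residual action. The endomorphism ring of its unit is $Q$. We write $\Gamma:=\hom(\one,-)$, in $\cD$ and in the categories derived from it below.

\begin{lem}\label{complete}
The object $\one/\xi$ is a compact generator of $\cD$. The functor $\Gamma\colon\cD\to\Mod_Q$ is fully faithful and takes values in $\xi$-complete modules.
\end{lem}

\begin{proof}
Let $\lambda$ be the standard representation of $\TT$. The coinduced module $D^{\TT}\simeq\Sigma^{-1}D\otimes\TT_+$ is a compact generator, and it is the cofiber of $S^{-\lambda}\otimes D\to D$. As $D$ is even periodic, the homotopy fixed point spectral sequence degenerates and gives $S^{-\lambda}\otimes D\simeq\one$. Thus $D^{\TT}\simeq\one/a$ for some $a\in\pi_0Q$ with $Q/a\simeq D$, which means that $a$ is a unit multiple of $\xi$.

It follows that tensoring with $\one/\xi$ is conservative. So $\one[\xi^{-1}]=0$ in $\cD$, and $\Gamma P$ is always $\xi$-complete. Modulo $\xi$, the counit $\one\otimes_Q\Gamma P\to P$ is a map of colimit preserving functors of $P$ which is invertible on the generator. Hence the counit is invertible.
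\end{proof}

\subsection{Finiteness of Dualizable Objects}

Fix a large regular cardinal $\kappa$ and put
\[
\cZ:=\Mod_{Q[\xi^{-1}]}\big(\Ind(\cD^\kappa)\big),\qquad\cY:=\cZ\otimes\Sp_{T(n+1)}.
\]
The category $\cZ$ is compactly generated with compact unit. Its compact objects are the retracts of the objects $P[\xi^{-1}]$ with $P\in\cD^\kappa$. Mapping spectra between the latter are obtained from those of $\cD$ by inverting $\xi$.

\begin{prop}\label{fredholm}
Every dualizable object $N\in\cZ$ lies in the thick subcategory generated by the unit.
\end{prop}

\begin{proof}
Write $N$ and $N^\vee$ as retracts of $P[\xi^{-1}]$ and $P'[\xi^{-1}]$. After multiplication by powers of $\xi$, the duality data lift to maps $\eta\colon\one\to P\otimes P'$ and $\varepsilon\colon P'\otimes P\to\one$ in $\cD$. In $\cZ$, the map
\[
f:=(1\otimes\varepsilon)(\eta\otimes1)\colon P\longrightarrow P
\]
becomes $\xi^k$ times the projector onto $N$, for some $k$. Multiplying $\eta$ by a further power of $\xi$, we may assume that $f^2=\xi^kf$ holds in $\cD$.

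Let $H:=\pi_*\Gamma P$. This is a derived $\xi$-complete module over $\pi_*Q$, which is a noetherian graded ring of finite global dimension. We claim that $G:=\xi^kf(H)$ is finitely generated.

Put $C:=\one/\xi^{k+1}$. Since $C$ is compact, the map $1\otimes\eta\colon C\to(C\otimes P)\otimes P'$ factors through $P_0\otimes P'$ for some compact $P_0\to C\otimes P$. Hence $C\otimes f$ factors through $P_0$. By Lemma~\ref{complete}, $\pi_*\Gamma P_0$ is finitely generated. As $H/\xi^{k+1}H$ injects into $\pi_*\Gamma(C\otimes P)$, there is a finitely generated $H_0\subset f(H)$ with
\[
f(H)\subset H_0+\xi^{k+1}H.
\]
Applying $f$ gives $G\subset\xi^kH_0+\xi G$. So the derived $\xi$-complete module $G/\xi^kH_0$ is $\xi$-divisible, and it vanishes. This proves the claim.

We conclude that $\pi_*\Gamma N=G[\xi^{-1}]$ is finitely generated, so $\Gamma N$ is a perfect $Q[\xi^{-1}]$-module. Replacing $N$ by the cofiber of $\one\otimes_{Q[\xi^{-1}]}\Gamma N\to N$, it remains to show that $\Gamma N=0$ implies $N=0$. In that case $G$ is killed by a power of $\xi$, so some $\xi^jf$ is zero on $H$. By finite global dimension, a self-map of a $Q$-module which is zero on homotopy groups is nilpotent. Since $\Gamma$ is fully faithful on $\cD$, the projector onto $N$ is nilpotent, and $N=0$.
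\end{proof}

The category $\cY$ is the $I$-completion of $\cZ$. The endomorphism ring of its unit is $\widehat Q:=Q[\xi^{-1}]^\wedge_I$, and $\pi_0\widehat Q$ is non-zero and torsion free. Call an object of $\cY$ \emph{cellular} if it lies in the localizing subcategory generated by the unit. Since $\Gamma\colon\cY\to\Sp_{T(n+1)}$ preserves colimits, it identifies cellular objects with $T(n+1)$-local $\widehat Q$-modules.

\begin{cor}\label{cellular}
Let $S=\colim S_\alpha$ be a filtered colimit of dualizable commutative algebras in $\cY$. Then every dualizable $S$-module is cellular as an object of $\cY$.
\end{cor}

\begin{proof}
Let $C:=\one/(p,u_1,\dots,u_n)$. Each $N\in\cY$ lies in the localizing subcategory generated by $C\otimes N$, so it suffices to treat $C\otimes N$.

Let $S'$ be the colimit of the $S_\alpha$ formed in $\cZ$, so that $S$ is its completion. If $N$ is a dualizable $S$-module in $\cY$, then $C\otimes N$ is a dualizable $S'$-module in $\cZ$. Indeed, for every $S'$-module $Z$ the object $C^\vee\otimes Z$ is complete, so the internal mapping objects satisfy
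\[
\underline{\hom}_{S'}(C\otimes N,Z)\simeq\underline{\hom}_S(N,C^\vee\otimes Z)\simeq(C^\vee\otimes N^\vee)\otimes_{S'}Z.
\]
Taking $S=\one$, Proposition~\ref{fredholm} shows that dualizable objects of $\cY$ are cellular.

In general, the symmetric monoidal category of compact $S'$-modules in $\cZ$ is the filtered colimit of the categories of compact $S_\alpha$-modules. Duality data descend to a finite stage, so $C\otimes N\simeq S'\otimes_{S_\alpha}N_\alpha$ with $N_\alpha$ dualizable over $S_\alpha$. The completion $\widehat N_\alpha$ is a dualizable module over a dualizable algebra of $\cY$. It is therefore dualizable in $\cY$, and hence cellular. As $S_\alpha$ and $S$ are cellular too, so is $C\otimes N\simeq S\otimes_{S_\alpha}\widehat N_\alpha$.
\end{proof}

\subsection{Fiber Functors and the Lattice Theorem}

\begin{defn}
A \emph{fiber functor} is an exact symmetric monoidal functor $\omega\colon\cM_E^\dbl\to\Perf(E')$ on dualizable motives, where $E'=E_{n+1}(L')$ for an algebraically closed field $L'$.
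\end{defn}

\begin{prop}\label{fiber}
A fiber functor exists.
\end{prop}

\begin{proof}
The circle action on $D$ gives an equivariant ring map $\THH(D)\to D$. The symmetric monoidal finitary localizing invariant
\[
\cA\longmapsto\THH(\cA)\otimes_{\THH(D)}D
\]
defines a functor $\Mot_D\to\cD$. Lift it by Theorem~\ref{rigid}(2), and compose with $\Ind(\cD^\kappa)\to\cY$. We obtain a colimit preserving symmetric monoidal functor $\Delta\colon\cM_D\to\cY$.

By Proposition~\ref{mot-purity}, we have $U_D(R_0)\simeq\one$ and $U_D(R_\infty)\simeq\colim U_D(R_\alpha)$. Since $R_\alpha$ is finite free and separable, $\Perf(R_\alpha)$ is dualizable in $\Cat^\perf_{R_0}$. By Corollary~\ref{relative}, the algebra $S_\alpha:=\Delta U_D(R_\alpha)$ is therefore dualizable. It is also non-zero. Indeed, extension and restriction of scalars give maps $\one\to S_\alpha\to\one$ whose composite is the rank of $R_\alpha$, and $\pi_0\widehat Q$ is torsion free.

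Put $S:=\Delta U_D(R_\infty)\simeq\colim S_\alpha$. By Corollary~\ref{cellular}, these algebras are cellular. So $\Gamma S$ is a filtered colimit of non-zero $T(n+1)$-local commutative rings, and is non-zero. Choose a map $\Gamma S\to E'$ by Theorem~\ref{null}.

Lemma~\ref{igusa} and Corollary~\ref{relative} give symmetric monoidal functors
\[
\cM_E\longrightarrow\cM_{R_\infty}\longrightarrow\Mod_{U_D(R_\infty)}(\cM_D)\xrightarrow{\ \Delta\ }\Mod_S(\cY).
\]
By Corollary~\ref{cellular}, dualizable objects land in the full subcategory of $T(n+1)$-local $\Gamma S$-modules. Base change to $E'$ defines $\omega$, because dualizable $K(n+1)$-local $E'$-modules are perfect \cite[Proposition 10.11]{Mathew}.
\end{proof}

\begin{lem}\label{torsor}
For every fiber functor $\omega$, there is $\Omega\in\CAlg(\cM_E)$ such that $N\otimes\Omega\in\langle\Omega\rangle$ and $\KK(N\otimes\Omega)\simeq\omega(N)$, symmetric monoidally in $N\in\cM_E^\dbl$.
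\end{lem}

\begin{proof}
Put $\cR:=\Ind(\cM_E^\dbl)$. Let $\omega_*\colon\Mod_{E'}\to\cR$ be right adjoint to the extension of $\omega$, and set $\Omega_0:=\omega_*E'$. For dualizable $N$, the projection formula gives $N\otimes\Omega_0\simeq\omega_*\omega(N)$. This module lies in the thick subcategory generated by $\Omega_0$, and $\hom_\cR(\one,N\otimes\Omega_0)\simeq\omega(N)$.

Let $j\colon\cR\to\cM_E$ be the colimit preserving extension of the inclusion, and put $\Omega:=j\Omega_0$. The map $L_{T(n+1)}\hom_\cR(\one,-)\to\KK(j(-))$ is invertible on $\cM_E^\dbl$, and both sides preserve filtered colimits. So it is invertible everywhere, and the claim follows.
\end{proof}

Fix $\omega$ and the corresponding $\Omega$, and put $\Ktop(\cC):=\KK(M(\cC)\otimes\Omega)$. A \emph{point} of $\BB_\Omega$ is a commutative ring map $b\colon\BB_\Omega\to E_b:=E_n(L_b)$ with $L_b$ algebraically closed.

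\begin{thm}\label{lattice}
On smooth and proper $E$-linear categories, $\Ktop$ is a symmetric monoidal functor to $\Perf(E')$. The ring $\BB_\Omega$ has a point. For each point $b$, the map $E\to E_b$ is faithfully flat, the map $E'\to E_b$ is flat, and there is a symmetric monoidal natural isomorphism
\[
\HH(\cC)\otimes_EE_b\iso\Ktop(\cC)\otimes_{E'}E_b.
\]
\end{thm}

\begin{proof}
By Lemmas~\ref{monoidal} and~\ref{torsor}, $\Omega$ splits every smooth and proper $\cC$, and $\Ktop(\cC)\simeq\omega M(\cC)$. As $\KK(\Omega)\simeq E'\ne0$, a point exists by Theorems~\ref{nonzero} and~\ref{null}. The isomorphism is the base change of that in Theorem~\ref{comparison}, using Remark~\ref{HHE}.

Ring maps preserve the ideals that cut out the height strata of the formal group. So $\mm$ and $I_n\subset\pi_0E'$ each generate the maximal ideal $\mm_b$ of $\pi_0E_b$, while $u_n\in\pi_0E'$ maps to a unit. Thus $\pi_0E$ and $(\pi_0E')_{I_n}$ map to $\pi_0E_b$ by local homomorphisms of $n$-dimensional regular local rings whose closed fibers are fields. Such maps are faithfully flat.
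\end{proof}

Together with Proposition~\ref{fiber}, this proves Theorem~\ref{thmA}.

\section{Applications}

We keep the notation of Theorem~\ref{lattice}. In this section we prove Theorem~\ref{thmB} and relate the lattice to higher descent.

\subsection{Betti Numbers}

Let $\Lambda:=(\pi_0E'/I_n)[u_n^{-1}]=L'((u_n))$. For smooth and proper $\cC$, consider the finite dimensional $\Lambda$-vector space
\[
W_i(\cC):=\pi_i\big(\Ktop(\cC)\otimes_{E'}E'/I_n\big)[u_n^{-1}].
\]
Each point $b$ gives field embeddings $L\to L_b\leftarrow\Lambda$. Both $E/\mm$ and $E'/I_n$ become $E_b/\mm_b$ after base change to $E_b$. By flatness, Theorem~\ref{lattice} gives an isomorphism
\begin{equation}\label{residue}
V_i(\cC)\otimes_LL_b\cong W_i(\cC)\otimes_\Lambda L_b.
\end{equation}
It is natural in $\cC$, and for $\cC=\one$ and $i=0$ it sends $1$ to $1$.

\begin{cor}
Let $\mm'\subset\pi_0E'$ be the maximal ideal. For smooth and proper $\cC$ we have
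\[
\dim_LV_i(\cC)=\dim_\Lambda W_i(\cC)\le\dim_{L'}\pi_i\big(\Ktop(\cC)\otimes_{E'}E'/\mm'\big).
\]
In particular, $\dim_\Lambda W_i(\cC)$ does not depend on the fiber functor.
\end{cor}

\begin{proof}
The equality follows from \eqref{residue}. The $L'[[u_n]]$-module $\pi_i(\Ktop(\cC)\otimes_{E'}E'/I_n)$ is finitely generated of rank $\dim_\Lambda W_i(\cC)$. Its quotient by $u_n$ injects into the group on the right.
\end{proof}

\subsection{Chern Characters and Endofunctors}

\begin{lem}\label{scalars}
Let $c\in L$ and $c'\in\Lambda$ have the same image in $L_b$ for every point $b$. Then $c\in\Fp$.
\end{lem}

\begin{proof}
We may assume $c\ne0$, and then $c'\ne0$. Replacing both by their inverses if necessary, we may assume $c'\in L'[[u_n]]$. Choose lifts $\tilde c\in\pi_0E$ and $\tilde c'\in\pi_0E'$. Their difference is not a unit at any point of $\BB_\Omega$. By Theorem~\ref{null}, the ring $\BB_\Omega[(\tilde c'-\tilde c)^{-1}]$ is $T(n)$-acyclic. Proposition~\ref{frobenius} now gives $\tilde c^p-\tilde c\in\mm$, that is, $c^p=c$.
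\end{proof}

\begin{lem}\label{linear}
Let $V$ and $W$ be finite dimensional vector spaces over $L$ and $\Lambda$, with families of elements $(v_j)_{j\in J}$ and $(w_j)_{j\in J}$. Suppose that for every point $b$ there is an isomorphism $V\otimes_LL_b\cong W\otimes_\Lambda L_b$ taking each $v_j$ to $w_j$. If $N$ is the $\Fp$-span of the $v_j$, then $N\otimes_{\Fp}L\to V$ is injective.
\end{lem}

\begin{proof}
Choose $J_0\subset J$ indexing a basis of the $L$-span of the $v_j$. Since a point exists, $J_0$ also indexes a basis of the $\Lambda$-span of the $w_j$. For $j\in J$ write
\[
v_j=\sum_{i\in J_0}c_iv_i,\qquad w_j=\sum_{i\in J_0}c_i'w_i.
\]
Then $c_i$ and $c_i'$ agree at every point, so $c_i\in\Fp$ by Lemma~\ref{scalars}. Hence $N$ is spanned over $\Fp$ by the $L$-linearly independent family $(v_i)_{i\in J_0}$.
\end{proof}

\begin{thm}\label{finiteness}
Let $\cC\in\Cat_E$ be smooth and proper. Let $N\subset V_0(\cC)$ be the $\Fp$-span of the Chern characters. Let $N'\subset\mathrm{End}_L(V_i(\cC))$ be the $\Fp$-span of the operators induced by endomorphisms of $\cC$. Then the maps
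\[
N\otimes_{\Fp}L\longrightarrow V_0(\cC),\qquad N'\otimes_{\Fp}L\longrightarrow\mathrm{End}_L(V_i(\cC))
\]
are injective. Every element of $N'$ has characteristic polynomial with coefficients in $\Fp$.
\end{thm}

\begin{proof}
A morphism $\one\to\cC$ determines elements of $V_0(\cC)$ and $W_0(\cC)$, which correspond under \eqref{residue} by naturality. Likewise, an endomorphism of $\cC$ induces corresponding operators on $V_i(\cC)$ and $W_i(\cC)$. Lemma~\ref{linear} gives both injectivity statements.

An $\Fp$-linear combination of endomorphisms acts on $V_i(\cC)$ and on $W_i(\cC)$. By \eqref{residue}, the two characteristic polynomials agree over every $L_b$. We conclude by applying Lemma~\ref{scalars} to their coefficients.
\end{proof}

In particular $\dim_{\Fp}N\le\dim_LV_0(\cC)$ and $\dim_{\Fp}N'\le(\dim_LV_i(\cC))^2$, which proves Theorem~\ref{thmB}.

\subsection{Higher Descent and Characters}

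\begin{cor}\label{characters}
Let $A$ be a $\pi$-finite $p$-space, and let $(\cC_a)_{a\in A}$ be a local system of smooth and proper categories in $\Cat_E$. For every point $b$ there is a natural isomorphism
\[
\HH\big(\colim_{a\in A}\cC_a\big)\otimes_EE_b\iso\big(\colim_{a\in A}\Ktop(\cC_a)\big)\otimes_{E'}E_b,
\]
where the colimit on the right is formed in $K(n+1)$-local $E'$-modules.
\end{cor}

\begin{proof}
The category $\Cat_E$ is $\infty$-semiadditive and its tensor product preserves colimits. So $\pi$-finite colimits of dualizable objects are dualizable, and Theorem~\ref{lattice} applies to $\colim\cC_a$.

It remains to show that $M$ preserves $A$-indexed colimits. By Proposition~\ref{mot-purity} and Lemma~\ref{monoidal}, it suffices to check this for the functors $\cC\mapsto\KK(\cC^\omega\otimes_E\Perf(A'))$, where $A'$ is an $E$-algebra. The construction inside $\KK$ preserves colimits and takes values in $L_n^f$-local categories \cite[\S2]{BCSY}. So the claim follows from Theorem~\ref{descent}.
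\end{proof}

For the constant local system on the unit, the corollary reads
\[
E_b[\mathcal LA]\simeq E'[A]\otimes_{E'}E_b.
\]
This is a transchromatic character isomorphism of the kind proved in \cite{Stapleton,Ell3}, although we have not compared the maps. Corollary~\ref{characters} extends it to arbitrary smooth and proper coefficient categories.

\begin{thebibliography}{CMNN24}

\bibitem[And21]{Andreychev} G.~Andreychev. Pseudocoherent and perfect complexes and vector bundles on analytic adic spaces. arXiv:2105.12591.

\bibitem[AH18]{AH} B.~Antieau and J.~Heller. Some remarks on topological $K$-theory of dg categories. \emph{Proc. Amer. Math. Soc.} 146, 2018.

\bibitem[AR08]{AR} C.~Ausoni and J.~Rognes. The chromatic red-shift in algebraic $K$-theory. \emph{Enseign. Math.} 54, 2008.

\bibitem[BCSY23]{BCSY} S.~Ben-Moshe, S.~Carmeli, T.~M.~Schlank and L.~Yanovski. Descent and cyclotomic redshift for chromatically localized algebraic $K$-theory. arXiv:2309.07123.

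\bibitem[Bla16]{Blanc} A.~Blanc. Topological $K$-theory of complex noncommutative spaces. \emph{Compos. Math.} 152, 2016.

\bibitem[BGT13]{BGT} A.~J.~Blumberg, D.~Gepner and G.~Tabuada. A universal characterization of higher algebraic $K$-theory. \emph{Geom. Topol.} 17, 2013.

\bibitem[BGT14]{BGT2} A.~J.~Blumberg, D.~Gepner and G.~Tabuada. Uniqueness of the multiplicative cyclotomic trace. \emph{Adv. Math.} 260, 2014.

\bibitem[BSY22]{BSY} R.~Burklund, T.~M.~Schlank and A.~Yuan. The chromatic Nullstellensatz. arXiv:2207.09929.

\bibitem[CMM21]{CMM} D.~Clausen, A.~Mathew and M.~Morrow. $K$-theory and topological cyclic homology of henselian pairs. \emph{J. Amer. Math. Soc.} 34, 2021.

\bibitem[CMNN24]{CMNN} D.~Clausen, A.~Mathew, N.~Naumann and J.~Noel. Descent and vanishing in chromatic algebraic $K$-theory via group actions. \emph{Ann. Sci. \'Ec. Norm. Sup\'er.} 57, 2024.

\bibitem[DH04]{DH} E.~S.~Devinatz and M.~J.~Hopkins. Homotopy fixed point spectra for closed subgroups of the Morava stabilizer groups. \emph{Topology} 43, 2004.

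\bibitem[Efi25]{Efimov} A.~I.~Efimov. Rigidity of the category of localizing motives. arXiv:2510.17010.

\bibitem[Hah16]{Hahn} J.~Hahn. On the Bousfield classes of $H_\infty$-ring spectra. arXiv:1612.04386.

\bibitem[HKR00]{HKR} M.~J.~Hopkins, N.~J.~Kuhn and D.~C.~Ravenel. Generalized group characters and complex oriented cohomology theories. \emph{J. Amer. Math. Soc.} 13, 2000.

\bibitem[KKP08]{KKP} L.~Katzarkov, M.~Kontsevich and T.~Pantev. Hodge theoretic aspects of mirror symmetry. \emph{Proc. Sympos. Pure Math.} 78, 2008.

\bibitem[Kon21]{Konovalov} A.~Konovalov. Nilpotent invariance of semi-topological $K$-theory of dg-algebras and the lattice conjecture. arXiv:2102.01566.

\bibitem[LMMT24]{LMMT} M.~Land, A.~Mathew, L.~Meier and G.~Tamme. Purity in chromatically localized algebraic $K$-theory. \emph{J. Amer. Math. Soc.} 37, 2024.

\bibitem[Lur17]{HA} J.~Lurie. \emph{Higher Algebra}. 2017.

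\bibitem[Lur18]{Ell2} J.~Lurie. Elliptic cohomology II: Orientations. Preprint, 2018.

\bibitem[Lur19]{Ell3} J.~Lurie. Elliptic cohomology III: Tempered cohomology. Preprint, 2019.

\bibitem[Mat16]{Mathew} A.~Mathew. The Galois group of a stable homotopy theory. \emph{Adv. Math.} 291, 2016.

\bibitem[MW24]{MW} S.~Meyer and F.~Wagner. $q$-Hodge complexes and refined $\TC^-$. arXiv:2410.23115.

\bibitem[NS18]{NS} T.~Nikolaus and P.~Scholze. On topological cyclic homology. \emph{Acta Math.} 221, 2018.

\bibitem[Per26]{Periods} $p$-adic periods of categories. Preprint, arXiv:2612.21650.

\bibitem[Rog08]{Rognes} J.~Rognes. Galois extensions of structured ring spectra. \emph{Mem. Amer. Math. Soc.} 192, 2008.

\bibitem[Sta13]{Stapleton} N.~Stapleton. Transchromatic generalized character maps. \emph{Algebr. Geom. Topol.} 13, 2013.

\bibitem[Yua24]{Yuan} A.~Yuan. Examples of chromatic redshift in algebraic $K$-theory. \emph{J. Eur. Math. Soc.}, 2024.

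\end{thebibliography}

\end{document}
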